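\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\NRD}{\mathrm{NRD}}
\newcommand{\CSP}{\mathrm{CSP}}
\newcommand{\BB}{\mathrm{BoolBCK}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}

\title{{\bf An Almost Linear Kernel for an Unbalanced Boolean Relation}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the kernelization exponent and the non-redundancy exponent of $\BB$, the Boolean relation formed by the five $3\times 3$ permutation matrices other than the identity. This relation goes back to Chen, Jansen, and Pieterse (2020), and is the standard test case for whether small kernels are confined to balanced relations. We show that both exponents are $1$: every instance on $n$ variables can be reduced in polynomial time to $n^{1+o(1)}$ of its constraints without changing its satisfying assignments. The result follows from a general theorem on relations that are defined over the rationals by a linear code $C$ and a polynomial of degree $k$. Such relations admit kernels with $n^{\rho+o(1)}$ constraints, where $\rho$ is the largest fractional transversal number of the supports of $k$ nonzero codewords. For every $C$ and $k$, the exponent $\rho$ is attained by the non-redundancy of some such relation.
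\end{abstract}

\section{Introduction}

An instance of the constraint satisfaction problem $\CSP(R)$, for a relation $R\subseteq D^r$ over a finite domain $D$, consists of $n$ variables and a collection of $r$-tuples of variables, called {\em constraints}. One has to decide whether some assignment maps all the constraints into $R$. An instance may have $n^r$ constraints, and {\em kernelization} asks how far this number can be lowered in polynomial time. For $r$-SAT with $r\geq 3$, Dell and van Melkebeek~\cite{DM14} showed that the exponent $r$ cannot be improved unless $\mathsf{NP}\subseteq\mathsf{coNP/poly}$. Other $\mathsf{NP}$-hard problems do much better. Jansen and Pieterse~\cite{JP19} showed that if $R$ is the zero set of a polynomial of degree $k$, then it suffices to keep $O(n^k)$ constraints, chosen so that their polynomials form a basis.

The combinatorial counterpart of this question is the {\em non-redundancy} $\NRD(R,n)$, introduced by Bessiere, Carbonnel, and Katsirelos~\cite{BCK20}. It is the largest size of an instance on $n$ variables in which each constraint is the only violated one under some assignment. It limits every kernel that deletes constraints and preserves the satisfying assignments (see~\cite{Car22}). By a theorem of Brakensiek and Guruswami~\cite{BG25}, it also governs the size of sparsifiers. Identifying the relations whose non-redundancy is $n^{1+o(1)}$ is a central problem of the area~\cite{BGJLW26}.

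Over the Boolean domain, the known route to a linear bound is balancedness. A relation $R\subseteq\{0,1\}^r$ is {\em balanced} if every alternating sum $t_1-t_2+\cdots+t_{2j+1}$ of its tuples that lies in $\{0,1\}^r$ belongs to $R$. Chen, Jansen, and Pieterse~\cite{CJP20} proved that balanced relations have kernels with $O(n)$ constraints. The Mal'tsev embeddings of Lagerkvist and Wahlstr\"om~\cite{LW20} give linear bounds over any domain, but they cover no further Boolean relations~\cite{BGJLW25}. In the opposite direction, if balancedness fails for a sum of three tuples, then a binary \textsc{or} is definable, and the non-redundancy is at least quadratic~\cite{CJP20,BGJLW26}.

The first remaining case is a failure for a sum of five tuples. It is represented by the relation
\[
\BB=\bigl\{X\in\{0,1\}^{3\times 3} \mid X \text{ is a permutation matrix other than the identity}\bigr\}.
\]
This relation is unbalanced, since the three transpositions minus the two $3$-cycles give the identity. Up to negating and reordering coordinates, it was singled out in~\cite[p.~2240]{CJP20}. The polynomial method gives it a kernel with $O(n^2)$ constraints. Brakensiek, Guruswami, Jansen, Lagerkvist, and Wahlstr\"om~\cite{BGJLW26} identified it as the simplest remaining obstacle to a classification. They proved lower bounds of the form $n^{1+c}$, with $c>0$, for all the non-trivial projections of its conditional version. A recent paper on upper bounds via locally decodable codes~\cite{BCG26} describes it as the frontier open question among Boolean relations. To the best of our knowledge, it was not known whether its exponent exceeds $1$.

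\subsection{Our Contribution}

We show that the exponent of $\BB$ is $1$. We obtain this from a sharp analysis of the polynomial method in the presence of linear equations.

\subsubsection{An Unbalanced Relation}

\begin{theorem}\label{thm:bool}
The problem $\CSP(\BB)$ is $\mathsf{NP}$-hard. There is a polynomial-time algorithm that, given an instance on $n$ variables, returns a subset of $n^{1+o(1)}$ of its constraints with the same satisfying assignments. Consequently, $\NRD(\BB,n)=n^{1+o(1)}$.
\end{theorem}

The theorem is unconditional. It shows that balancedness does not characterize the Boolean relations with almost linear non-redundancy, nor the $\mathsf{NP}$-hard Boolean problems with almost linear kernels. It also shows that the polynomial lower bounds of~\cite{BGJLW26} for the projections do not extend to the relation itself. The exponent $1$ is optimal for kernels unless $\mathsf{P}=\mathsf{NP}$, since a kernel of size $O(n^{1-\eps})$ could be iterated to solve the problem.

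\subsubsection{Polynomials Restricted to a Linear Code}

Our kernel resembles that of Haviv~\cite[Section~5]{Hav26} for uniformly rainbow free coloring. There, colors are encoded by vectors, each constraint is captured by a polynomial in these vectors, and a basis is kept. In one case the exponent is lowered by means of a linear dependency among the encodings: the color missing from a rainbow set equals a fixed vector minus the sum of the colors present. The row and column sums of a permutation matrix are dependencies of the same kind. Within a single constraint of $\BB$, they cannot lower the degree to $1$, because the relation is unbalanced. We therefore impose the dependencies of {\em all} the constraints at once, and only then choose a basis. The following definition describes the relations to which this applies.

\begin{definition}\label{def:definable}
Let $C\subseteq\Q^r$ be a nonzero subspace, called a {\em code}, and let $k\geq 1$. A relation $R\subseteq D^r$ is {\em $(C,k)$-definable} if there are maps $\iota_1,\ldots,\iota_r:D\to\Q^e$ and a rational polynomial $p$ of degree at most $k$ on $e\times r$ matrices with the following property. A tuple $a$ lies in $R$ if and only if the matrix $M(a)=(\iota_1(a_1),\ldots,\iota_r(a_r))$ has all its rows in $C$ and satisfies $p(M(a))=0$.
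\end{definition}

The {\em fractional transversal number} of nonempty sets $J_1,\ldots,J_k\subseteq[r]$ is the minimum of $\sum_i y_i$ over all $y\in\R_{\geq 0}^r$ such that $\sum_{i\in J_j}y_i\geq 1$ for every $j$. Let $\rho_k(C)$ be the largest fractional transversal number of the supports of $k$ nonzero codewords, not necessarily distinct. We always have $\rho_k(C)\geq 1$, with equality if every $k$ such supports have a common element.

\begin{theorem}\label{thm:main}
Let $C\subseteq \Q^r$ be a code, let $k\geq 1$, and set $\rho=\rho_k(C)$.
\begin{enumerate}
\item For every $(C,k)$-definable relation $R$, there is a polynomial-time algorithm that, given an instance of $\CSP(R)$ on $n$ variables, returns a subset of at most $n^{\rho+o(1)}$ of its constraints with the same satisfying assignments. In particular, $\NRD(R,n)\leq n^{\rho+o(1)}$.
\item Some $(C,k)$-definable relation $R$ satisfies $\NRD(R,n)=\Omega(n^{\rho})$.
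\end{enumerate}
\end{theorem}

For $C=\Q^r$ we have $\rho_k(C)=\min(k,r)$, the exponent of the usual polynomial method. For $\BB$, we take $k=2$ and let $C$ be the space of $3\times 3$ matrices whose row and column sums vanish. Any two nonzero matrices of this kind have intersecting supports, so $\rho_2(C)=1$.

The algorithm consists of two rounds of Gaussian elimination, and the work lies in bounding the size of its output. For a set $J$ of positions, call two constraints adjacent if they have the same variable in some position of $J$, and call the connected components {\em $J$-links}. We prove that, on a suitable part of the instance, every solution of the linear equations is a sum of local pieces. Each piece belongs to a set $J$ that contains the support of a nonzero codeword, and has only $n^{o(1)}$ degrees of freedom on each $J$-link (Theorem~\ref{thm:decomp}). If two such sets share a position, then the products of their pieces have only $n^{o(1)}$ degrees of freedom per variable.

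Several ideas in the proof come from elsewhere. The passage from small links to large ones is a form of Garland's method~\cite{Gar73}, in the spirit of its treatment by almost orthogonal subspaces~\cite{DJ02}. That method requires links with strong spectral expansion, which arbitrary instances lack. We replace this requirement by small-set expansion and low threshold rank, as in Arora, Barak, and Steurer~\cite{ABS15}, using an iteration of the kind introduced by Nash~\cite{Nash58}. The links may then carry approximate solutions. We make these exact by adding new unknowns, and control the new unknowns by a reweighting modeled on the leverage score lemma of Cohen et al.~\cite{CLMMPS15}. The lower bound in Theorem~\ref{thm:main} is an \textsc{or} construction with grouped variables, as in~\cite{BG25,BGJLW25}.

\subsection{Outline}

Section~\ref{sec:prelim} fixes notation and states the tools we use. Section~\ref{sec:regular} shows how to pass to a part of the instance whose links expand, and Section~\ref{sec:decomp} proves the decomposition into local pieces. Theorem~\ref{thm:main} is proved in Section~\ref{sec:bounds}, and Theorem~\ref{thm:bool} in Section~\ref{sec:app}. Section~\ref{sec:conclude} discusses the limits of the method.

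\section{Preliminaries}\label{sec:prelim}

We write $[r]=\{1,\ldots,r\}$, and reserve the letters $I$ and $J$ for nonempty subsets of $[r]$. Projections are orthogonal, and $M\preceq M'$ means that $M'-M$ is positive semidefinite.

\subsection{Systems and Cocycles}

\begin{definition}
A {\em system} is a nonempty finite set $H$ with $r$ partitions. The classes of the $i$th partition are the {\em points of color $i$}, and points of different colors are regarded as distinct. We write $n(H)$ for the total number of points. A {\em subsystem} is a nonempty subset of $H$ with partitions that refine the induced ones. The {\em $J$-links} of $H$ are the classes of the finest partition that is coarser than all the partitions with colors in $J$.
\end{definition}

The $\{i\}$-links are the points of color $i$. For $I\subseteq J$, each $J$-link is a union of $I$-links. Each $J$-link of a subsystem is contained in a $J$-link of the system.

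We fix a code $C$ and a matrix $A\in\Q^{m\times r}$ with kernel $C$ and columns $A_1,\ldots,A_r$. A set $J$ is {\em dependent} if the columns indexed by $J$ are linearly dependent, that is, if $J$ contains the support of a nonzero codeword. Otherwise it is {\em independent}. A {\em cocycle} of $H$ is a tuple $(f_1,\ldots,f_r)$ of real functions on $H$ such that $f_i$ is constant on each point of color $i$, and $\sum_i f_i(\tau)A_i=0$ for all $\tau\in H$. A cocycle restricts to a cocycle of every subsystem.

Let $\calE$ be the Euclidean space of functions $H\to\R^m$. An operator on $\calE$, or on a direct sum of copies of $\calE$, is {\em $J$-local} if it is block diagonal with respect to the $J$-links. A subspace is $J$-local if its projection is. For such objects, the dimension, trace, or eigenvalues {\em on a link} are those of the corresponding block. If $I\subseteq J$, then $I$-local objects are $J$-local.

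We often consider a sequence of systems whose sizes $T=|H|$ tend to infinity, and suppress the index of the sequence. Bounds of the form $T^{o(1)}$ are then uniform over all elements, links, and subsets of $H$.

\subsection{Tools}

We use Brouwer's fixed point theorem and the following fractional form of Shearer's inequality.

\begin{lemma}[\cite{AGM13}]\label{lemma:shearer}
Let $X$ be a finite set of $k$-tuples, let $K_1,\ldots,K_r\subseteq[k]$, and let $y_1,\ldots,y_r\geq 0$ satisfy $\sum_{i:\,j\in K_i}y_i\geq 1$ for all $j\in[k]$. Then $|X|\leq\prod_i|X_i|^{y_i}$, where $X_i$ is the projection of $X$ to the coordinates in $K_i$.
\end{lemma}

One proof uses the following standard facts on $C^*$-algebras (see~\cite{Murphy90}). The quotient by a closed two-sided ideal is a $C^*$-algebra. Unital $*$-homomorphisms preserve order and commute with continuous functions of self-adjoint elements. Finally, the direct sum of all irreducible representations is faithful. Hence, a self-adjoint matrix over a unital $C^*$-algebra is $\succeq c$ whenever its image under every irreducible representation of the algebra is $\succeq c$.

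\section{Regular Subsystems}\label{sec:regular}

In this section, we show that large systems have large subsystems in which small sets expand. We then derive a consequence for products of local operators.

\begin{definition}\label{def:regular}
A sequence of systems with $T\to\infty$ is {\em regular} if there are a constant $\eps\in(0,1)$ and numbers $s_J$, one for each $J$ and each system, such that the following hold.
\begin{enumerate}
\item[(R1)] Every $J$-link has at most $s_J$ elements.
\item[(R2)] If $J=I\cup I'$, $S$ is a union of $I$-links, $S'$ is a union of $I'$-links, and $\sigma=\max(|S|,|S'|)$, then
$|S\cap S'|\leq T^{o(1)}\cdot\sigma\cdot(\sigma/s_J)^{\eps}$.
\end{enumerate}
\end{definition}

Applying (R2) with $I=I'=J$ and $S=S'=v$ gives, for every $J$-link $v$,
\begin{equation}\label{eq:size}
s_J\cdot T^{-o(1)}\leq |v|\leq s_J .
\end{equation}

\subsection{Finding a Regular Subsystem}

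\begin{lemma}\label{lemma:regular}
Let $\rho\geq 1$ and $\gamma>0$, and consider a sequence of systems $H_0$ with $|H_0|\to\infty$ and $|H_0|\geq n(H_0)^{\rho+\gamma}$. Then there is a regular sequence of subsystems $H$ such that $T=|H|$ satisfies $T\geq n(H)^{\rho}\cdot T^{\Omega(1)}$.
\end{lemma}

\begin{proof}
Set $\beta=\gamma/(\rho+\gamma)$ and $\eps=\beta/2^{r+1}$. For a system $K$, let $s_J(K)$ be the largest size of a $J$-link. Among all subsystems of $H_0$, let $H_1$ maximize
\[
\Phi(K)=\frac{|K|}{n(K)^{\rho}\cdot\prod_{|J|\geq 2}s_J(K)^{\eps}},
\]
and write $T_1=|H_1|$ and $n_1=n(H_1)$. Then
\begin{equation}\label{eq:dense}
T_1/n_1^{\rho}\geq\Phi(H_1)\geq\Phi(H_0)\geq|H_0|^{\beta-2^r\eps}=|H_0|^{\beta/2}.
\end{equation}
Let $d=\lceil rT_1/n_1\rceil$. Since $n_1\leq rT_1$, we have $d\leq 2rT_1/n_1$. Set $s_J=s_J(H_1)$ for $|J|\geq 2$, and $s_J=d$ for $|J|=1$.

Split each point of $H_1$ into as few points of size at most $d$ as possible. The resulting system $H_2$ has at most $n_1+rT_1/d\leq 2n_1$ points. Let $K$ be a subset of $H_2$ with the induced partitions. It has at most $2n_1$ points, and its links lie within those of $H_1$. So the choice of $H_1$ implies that
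\begin{equation}\label{eq:max}
|K|\leq 2^{\rho}\,T_1\cdot(s_J(K)/s_J)^{\eps}\qquad\text{whenever }|J|\geq 2 .
\end{equation}

We now delete elements from $H_2$, discarding points that become empty. Let $\kappa=2^{\rho+r+2}(2+\log_2(rT_1))$. Suppose that $|J|\geq 2$ and that $X$ is a nonempty set of current points with colors in $J$. An element is {\em spanned} by $X$ if all of its points with colors in $J$ belong to $X$. We call $X$ {\em $J$-dense} if it spans more than $\kappa\, d|X|\,(d|X|/s_J)^{\eps}$ current elements. As long as a dense set exists, we delete all the elements of all its points. The sets chosen in this process are pairwise disjoint.

Group the chosen sets according to $J$ and to $j=\lceil\log_2|X|\rceil$. There are at most $2^r(2+\log_2(rT_1))$ groups. For one group, let $K$ consist of the elements spanned by its sets when they were chosen. By disjointness, each $J$-link of $K$ is spanned by a single set, so $s_J(K)\leq d2^j$. Hence, by~\eqref{eq:max},
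\[
\kappa\cdot\Bigl(\sum_X d|X|\Bigr)\cdot(d2^{j-1}/s_J)^{\eps}\leq|K|\leq 2^{\rho}\,T_1\cdot(d2^j/s_J)^{\eps}.
\]
The group thus causes at most $\sum_X d|X|\leq 2^{\rho+1}T_1/\kappa$ deletions. All groups together cause at most $T_1/2$.

Next, as long as some point has fewer than $d/(16r)$ elements, we delete them. This removes at most $2n_1d/(16r)\leq T_1/4$ elements and creates no dense set. Let $H$ be the final system. We have $T\geq T_1/4$ and $n(H)\leq 2n_1$, so~\eqref{eq:dense} gives $T\to\infty$ and $T\geq n(H)^\rho\, T^{\Omega(1)}$.

Property (R1) is clear. For $|J|=1$, property (R2) holds because every point has at least $s_J/(16r)$ elements. For $|J|\geq 2$, let $X$ consist of the points with colors in $I$ that lie in $S$, and the points with colors in $I'$ that lie in $S'$. Then $d|X|\leq 32r^2\sigma$, and $X$ spans every element of $S\cap S'$. Since $X$ is not $J$-dense and $\kappa=O(\log T)$, property (R2) follows.
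\end{proof}

\subsection{Products of Local Operators}

Fix a regular sequence. Let $E_I$ be the projection on $\R^H$ that averages a function over each $I$-link.

\begin{lemma}\label{lemma:return}
For $J=I\cup I'$ and every fixed $h\geq 1$, each diagonal entry of $(E_IE_{I'}E_I)^h$ is at most $T^{\theta_h+o(1)}/s_J$, where $\theta_h=(1+\eps/2)^{-h}$.
\end{lemma}

\begin{proof}
Let $f\geq 0$ have sum $1$ and be constant on $I$-links, and let $g=E_{I'}f$. Write $a=\|f\|^2$ and $b=\|g\|^2=\langle f,g\rangle$, so that $1/T\leq b\leq a$. We claim that
\begin{equation}\label{eq:nash}
(s_J b)^{1+\eps/2}\leq T^{o(1)}\cdot s_J a .
\end{equation}
The elements at which $f<b/4$ or $g<b/4$ contribute at most $b/2$ to $\langle f,g\rangle$. The values at the other elements lie in $O(\log T)$ dyadic ranges. Hence, there are $x,y\geq b/4$ such that the sets $S=\{f\geq x\}$ and $S'=\{g\geq y\}$ satisfy
\[
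b\leq O(\log^2T)\cdot xy\,|S\cap S'|.
\]
Both sets have size at most $4/b$. Multiplying (R2) by the inequality $|S\cap S'|\leq\min(|S|,|S'|)$, we obtain
\[
|S\cap S'|^2\leq T^{o(1)}\cdot|S|\,|S'|\cdot(s_Jb)^{-\eps}.
\]
Since $x^2|S|\leq a$ and $y^2|S'|\leq a$, it follows that $b\leq T^{o(1)}a\,(s_Jb)^{-\eps/2}$. This proves~\eqref{eq:nash}, and the same argument applies with $I$ and $I'$ exchanged.

Now fix $\tau\in H$, and set $g_0=E_I\mathbf{1}_{\tau}$, $g_1=E_{I'}g_0$, $g_2=E_Ig_1$, and so on. The diagonal entry at $\tau$ equals $\|g_h\|^2$. By~\eqref{eq:size}, we have $s_J\|g_0\|^2\leq T^{1+o(1)}$. Applying~\eqref{eq:nash} $h$ times completes the proof.
\end{proof}

\begin{definition}
A sequence of $J$-local operators on $\calE$ is {\em $J$-flat} if its norms are bounded and all its matrix entries have absolute value at most $T^{o(1)}/s_J$. It is {\em $J$-smooth} if, for every fixed $\eta>0$, it is within distance $\eta$ in operator norm of a $J$-flat sequence.
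\end{definition}

\begin{lemma}\label{lemma:smooth}
The following statements hold.
\begin{enumerate}
\item The product of an $I$-smooth sequence and an $I'$-smooth sequence is $(I\cup I')$-smooth.
\item For every fixed $\eta>0$, a $J$-smooth sequence has at most $T^{o(1)}$ singular values above $\eta$ on each $J$-link.
\end{enumerate}
\end{lemma}

\begin{proof}
For Item~1, it suffices by approximation to consider $N=FF'$, where $F$ is $I$-flat and $F'$ is $I'$-flat. Set $J=I\cup I'$ and fix $\eta>0$. Let $Q$ and $Q'$ be the spectral projections of $N^*N$ and $NN^*$ for the interval $[\eta^2,\infty)$. Both are $J$-local.

By (R1), the entries of $F$ and $F'$ are bounded in absolute value by $T^{o(1)}$ times the corresponding entries of $E_I$ and $E_{I'}$. For fixed $h$, the entries of $(NN^*)^h$ are therefore bounded by $T^{o(1)}$ times those of $(E_IE_{I'}E_I)^h$. Since $Q'\preceq\eta^{-2h}(NN^*)^h$, Lemma~\ref{lemma:return} bounds the diagonal entries of $Q'$ by $T^{\theta_h+o(1)}/s_J$. This holds for every $h$, and $\theta_h\to 0$, so these entries are at most $T^{o(1)}/s_J$. The same is true of $Q$.

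The $(x,y)$ entry of $NQ=Q'NQ$ has absolute value at most $\|N\|\sqrt{Q'_{xx}Q_{yy}}$. Hence $NQ$ is $J$-flat. As $\|N-NQ\|\leq\eta$, Item~1 follows.

For Item~2, take a $J$-flat approximation within distance $\eta/2$. By (R1), its squared Frobenius norm on each $J$-link is at most $T^{o(1)}$. So it has at most $T^{o(1)}$ singular values above $\eta/2$ there, and the claim follows.
\end{proof}

\section{A Local Decomposition of Cocycles}\label{sec:decomp}

This section is devoted to the following theorem.

\begin{theorem}\label{thm:decomp}
For every regular sequence, there are sets $H^*\subseteq H$ with $|H^*|\geq T/2$, and spaces $F_{J,i}\subseteq\R^{H^*}$ for all dependent sets $J$ and all $i\in[r]$, with the following properties.
\begin{enumerate}
\item For every $J$-link $v$, the restriction of $F_{J,i}$ to $v\cap H^*$ has dimension at most $T^{o(1)}$.
\item For every cocycle $f$ and every $i\in [r]$, the restriction of $f_i$ to $H^*$ lies in $\sum_J F_{J,i}$.
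\end{enumerate}
\end{theorem}

We first enlarge the linear system that defines the cocycles, so that it has a spectral gap on every link. We then choose weights that spread the new unknowns evenly over their links. Finally, we show by induction that each link contributes few new unknowns and few new solutions.

\subsection{The Enlarged Linear System}

Choose $c_0\in(0,1]$ such that $\|\sum_{i\in J}x_iA_i\|^2\geq c_0\sum_{i\in J}x_i^2\|A_i\|^2$ for all independent sets $J$ and all real $x_i$. For $j\geq 1$, set
\[
\eta_j=c_{j-1}/4\qquad\text{and}\qquad c_j=2^{-r}c_{j-1}\eta_j .
\]
These constants depend only on $A$, and they decrease with $j$.

Given weights $w\in[0,1]^H$, let $B_J\subseteq\calE$ be the space of all functions
\[
\tau\mapsto w(\tau)\sum_{i\in J}f_i(\tau)A_i,
\]
where $f_i$ is constant on the points of color $i$. Let $\Pi_J$ be the projection onto $B_J$, and let $S_J=\sum_{I\subsetneq J}\Pi_I$. The range of $S_J$ lies in $B_J$, so $S_J$ commutes with $\Pi_J$.

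Let $G_J$ be the span of the eigenvectors of $S_J$ in $B_J$ with eigenvalue at most $\eta_{|J|}$, and let $P_J$ be the projection onto $G_J$. In particular, $G_{\{i\}}=B_{\{i\}}$. The spaces $G_J$ with $|J|\geq 2$ are the new unknowns. Form the external orthogonal direct sum $\calG_J=\bigoplus_{I\subseteq J}G_I$, and let $Z_J\subseteq\calG_J$ consist of the tuples whose components sum to zero in $\calE$. For $I\subseteq J$, we regard $\calG_I$ as a subspace of $\calG_J$. All the objects indexed by $J$ are $J$-local.

\begin{lemma}\label{lemma:gap}
For all weights $w$ and every $J$, we have $\sum_{I\subseteq J}P_I\succeq c_{|J|}\Pi_J$. Moreover, if $J$ is independent, then $Z_J=0$.
\end{lemma}

\begin{proof}
The inequality is clear for $|J|=1$. For $j=|J|\geq 2$, induction gives
\[
S_J\preceq 2^rc_{j-1}^{-1}\sum_{I\subsetneq J}P_I .
\]
The definition of $G_J$ gives $S_J+P_J\succeq\eta_j\Pi_J$. Together, these imply the inequality.

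Suppose that $J$ is independent. For each $I\subseteq J$, the summation map $\bigoplus_{i\in I}B_{\{i\}}\to B_I$ is surjective and multiplies squared norms by at least $c_0$. Hence $\sum_{i\in I}\Pi_{\{i\}}\succeq c_0\Pi_I$. For $|I|\geq 2$, this gives $S_I\succeq c_0\Pi_I$, and so $G_I=0$. Thus $\calG_J=\bigoplus_{i\in J}B_{\{i\}}$, on which summation is injective.
\end{proof}

\subsection{Choosing the Weights}

Let $\chi_j:[0,\infty)\to[0,1]$ be a continuous function that equals $1$ on $[0,\eta_j]$ and $0$ on $[2\eta_j,\infty)$. Set $R_J=\chi_{|J|}(S_J)\Pi_J$, so that $P_J\preceq R_J\preceq\Pi_J$. Let $\ell_J(\tau)\in[0,m]$ be the trace of the $m\times m$ diagonal block of $R_J$ at $\tau$. On positive weights, the spaces $B_J$ have constant dimension, and so $\Pi_J$, $R_J$, and $\ell_J$ depend continuously on $w$.

\begin{lemma}\label{lemma:weights}
Let $\Lambda=2^{r+1}\ln(1+mT)$. There is a vector $w\in[0,1]^H$ with at least $T/2$ nonzero entries such that, for every $J$, every $J$-link $v$, and every $\tau\in v$,
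\[
\ell_J(\tau)\leq\frac{\Lambda}{|v|}\Bigl(1+\sum_{\tau'\in v}\ell_J(\tau')\Bigr).
\]
\end{lemma}

\begin{proof}
For positive weights $w$ and an element $\tau$ of a $J$-link $v$, define
\[
\lambda_J(\tau)=\frac{|v|\cdot\ell_J(\tau)}{1+\sum_{\tau'\in v}\ell_J(\tau')\cdot\min\bigl(1,\,w(\tau')/w(\tau)\bigr)},
\qquad\lambda(\tau)=\sum_J\lambda_J(\tau).
\]
Order $v$ by non-increasing weight. The denominator at $\tau$ is at least $1$ plus the sum of $\ell_J$ over the elements up to and including $\tau$. Comparison with $\int dx/(1+x)$ gives $\sum_{\tau\in v}\lambda_J(\tau)\leq|v|\ln(1+mT)$. Hence $\sum_{\tau\in H}\lambda(\tau)\leq\Lambda T/2$.

For $\theta\in(0,1)$, consider the map from $[\theta,1]^H$ to itself that replaces each $w(\tau)$ by the number in $[\theta,1]$ closest to $w(\tau)+\Lambda-\lambda(\tau)$. This map is continuous, so it has a fixed point $w_\theta$. At the fixed point,
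\[
w_\theta(\tau)<1\ \Longrightarrow\ \lambda(\tau)\geq\Lambda,\qquad\qquad
w_\theta(\tau)>\theta\ \Longrightarrow\ \lambda(\tau)\leq\Lambda .
\]
The first implication shows that at least $T/2$ entries of $w_\theta$ equal $1$. Keeping $H$ fixed, let $\theta\to 0$ along a sequence for which $w_\theta$ converges to some $w$, and each $\Pi_J(w_\theta)$ converges to some projection $\Pi_J^\infty$. The support $H^*$ of $w$ has size at least $T/2$.

We claim that $\Pi_J^\infty$ agrees with $\Pi_J(w)$ on the functions supported on $H^*$. Every vector of $B_J(w)$ is a limit of vectors of $B_J(w_\theta)$, so it is fixed by $\Pi_J^\infty$. If $y$ is supported on $H^*$ and orthogonal to $B_J(w)$, then $(w/w_\theta)y$ is orthogonal to $B_J(w_\theta)$ and tends to $y$. So $\Pi_J^\infty y=0$, and the claim follows.

By the claim, the functions supported on $H^*$ form an invariant subspace for all the $\Pi_J^\infty$. Therefore, for $\tau\in H^*$, the value of $\ell_J(\tau)$ at $w_\theta$ tends to its value at $w$. For such $\tau$, we eventually have $w_\theta(\tau)>\theta$, and thus $\lambda_J(\tau)\leq\Lambda$. In the denominator of $\lambda_J(\tau)$, the terms with $\tau'\notin H^*$ tend to $0$. Taking the limit gives the required inequality. For $\tau\notin H^*$, we have $\ell_J(\tau)=0$ at $w$.
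\end{proof}

For the rest of the section, we fix these weights in each system of the regular sequence.

\subsection{From Small Links to Large Ones}

For $|J|\geq 2$, let $\partial_J:\bigoplus_{I\subsetneq J}G_I\to\calE$ be the summation map. Its range is $B_J$, and $\partial_J\partial_J^*=\sum_{I\subsetneq J}P_I$. On its domain, define the $J$-local operator
\[
L_J=\partial_J^*\partial_J+\sum_{I\subsetneq J}(\text{projection onto }Z_I).
\]

\begin{lemma}\label{lemma:garland}
Let $|J|\geq 2$ and $c=c_{|J|-1}$. Suppose that $P_I$ is $I$-flat for every $I\subsetneq J$. Then $L_J$ has at most $T^{o(1)}$ eigenvalues below $c/2$ on each $J$-link.
\end{lemma}

\begin{proof}
Let $\mathfrak{B}$ be the $C^*$-algebra of bounded sequences of $J$-local operators on the complexification of $\calE$, with the supremum norm. Let $\mathfrak{K}$ consist of the sequences that have, for every fixed $\eta>0$, at most $T^{o(1)}$ singular values above $\eta$ on each $J$-link. The usual singular value inequalities show that $\mathfrak{K}$ is a closed two-sided ideal. If $\mathfrak{K}=\mathfrak{B}$, there is nothing to prove. Otherwise, let $\mathfrak{A}$ be the unital $C^*$-subalgebra of $\mathfrak{B}/\mathfrak{K}$ generated by the images $p_I$ of the sequences $P_I$ with $I\subsetneq J$. By Lemma~\ref{lemma:smooth},
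\begin{equation}\label{eq:words}
p_{I_1}p_{I_2}\cdots p_{I_h}=0\qquad\text{whenever }I_1\cup\cdots\cup I_h=J .
\end{equation}

We now write $L_J$ as a matrix whose rows and columns are indexed by the nonempty proper subsets of $J$. Let $\Gamma$ have the entries $P_{I'}P_{I''}$, and let $\Delta$ be diagonal with the entries $P_{I'}$. For $I\subsetneq J$, obtain $\Gamma_I$ and $\Delta_I$ from these matrices by replacing with zero the rows and columns that are not subsets of $I$. The nonzero eigenvalues of $\Gamma_I$ are those of $\sum_{I'\subseteq I}P_{I'}$, so they are at least $c$ by Lemma~\ref{lemma:gap}. Hence, with $\varphi(x)=\max(0,1-x/c)$, the projection onto $Z_I$ equals $\Delta_I\varphi(\Gamma_I)$, and
\begin{equation}\label{eq:local}
\Gamma_I+\Delta_I\varphi(\Gamma_I)+(1-\Delta_I)\succeq c .
\end{equation}
The matrix
\[
\widetilde L=\Gamma+\sum_{I\subsetneq J}\Delta_I\varphi(\Gamma_I)+(1-\Delta)
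\]
is the direct sum of $L_J$ and an identity operator. Modulo $\mathfrak{K}$, its entries lie in $\mathfrak{A}$.

Let $\pi$ be an irreducible representation of $\mathfrak{A}$. Suppose that $\pi(x)\neq 0$ and $\pi(p_I)\neq 0$. By irreducibility, applying products of generators to the range of $\pi(x)$ spans a dense subspace. So some product $y$ of generators satisfies $\pi(p_Iyx)\neq 0$. Repeating this step, we find a product that has nonzero image and contains every generator with nonzero image. By~\eqref{eq:words}, the sets indexing these generators do not cover $J$. Thus they all lie in a single set $I\subsetneq J$.

For this set, $\pi(\Gamma)=\pi(\Gamma_I)$ and $\pi(\Delta)=\pi(\Delta_I)$. Dropping the other positive semidefinite summands of $\widetilde L$ and using~\eqref{eq:local}, we obtain $\pi(\widetilde L)\succeq c$.

As $\pi$ was arbitrary, $\widetilde L\succeq c$ modulo $\mathfrak{K}$. For $\psi(x)=\max(0,c-x)$, all the entries of $\psi(\widetilde L)$ therefore lie in $\mathfrak{K}$. Each eigenvalue of $L_J$ below $c/2$ gives an eigenvalue of $\psi(\widetilde L)$ above $c/2$, and the lemma follows.
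\end{proof}

Let $N_J$ be the orthogonal complement of $\sum_{I\subsetneq J}Z_I$ in $Z_J$. This space is $J$-local.

\begin{lemma}\label{lemma:induction}
For every $J$, the sequence $P_J$ is $J$-flat, and $N_J$ has dimension at most $T^{o(1)}$ on each $J$-link.
\end{lemma}

\begin{proof}
We use induction on $|J|$. We first show that $R_J$ has trace at most $T^{o(1)}$ on each $J$-link. For $|J|=1$, the trace is at most $1$. For $|J|\geq 2$, set $c=c_{|J|-1}$. On a given link, the trace is at most the number of eigenvalues of $S_J$ on $B_J$ that are below $2\eta_{|J|}=c/2$. The operator $\partial_J\partial_J^*$ has range $B_J$ and satisfies $\partial_J\partial_J^*\preceq S_J$. So it has at least as many eigenvalues in $(0,c/2)$, and so does $\partial_J^*\partial_J$. The corresponding eigenvectors of $\partial_J^*\partial_J$ are orthogonal to the kernel of $\partial_J$, which contains $Z_I$ for all $I\subsetneq J$. They are therefore eigenvectors of $L_J$ with the same eigenvalues. By Lemma~\ref{lemma:garland} and the induction hypothesis, their number is at most $T^{o(1)}$.

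Lemma~\ref{lemma:weights} and~\eqref{eq:size} now give $\ell_J(\tau)\leq T^{o(1)}/s_J$ for all $\tau$. Since $0\preceq P_J\preceq R_J$, the same bound holds for the diagonal entries of $P_J$, and hence for all of its entries. So $P_J$ is $J$-flat. Also, $G_J$ has dimension at most $T^{o(1)}$ on each link.

Finally, $N_J=0$ for $|J|=1$. For $|J|\geq 2$, a vector of $N_J$ whose $G_J$-component vanishes lies in the kernel of $L_J$. On each link, we thus have $\dim N_J\leq\dim G_J+\dim\ker L_J\leq T^{o(1)}$.
\end{proof}

\subsection{Proof of the Decomposition}

\begin{proof}[Proof of Theorem~\ref{thm:decomp}]
Let $H^*$ be the support of $w$, and fix $i\in[r]$. If $A_i=0$, then $\{i\}$ is dependent. In this case, we let $F_{\{i\},i}$ consist of the functions that are constant on the points of color $i$, and set $F_{J,i}=0$ for all other $J$.

Suppose that $A_i\neq 0$. The $G_{\{i\}}$-component of a vector of $\calG_{[r]}$ has the form $\tau\mapsto w(\tau)g(\tau)A_i$, and it determines $g$ on $H^*$. Let $F_{J,i}$ be the image of $N_J$ under the resulting linear map to $\R^{H^*}$. Item~1 follows from Lemma~\ref{lemma:induction}.

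For Item~2, a cocycle $f$ defines a vector of $Z_{[r]}$. Its $G_{\{i'\}}$-component is $wf_{i'}A_{i'}$ for each $i'\in[r]$, and its other components vanish. By induction, $Z_{[r]}=\sum_JN_J$, and by Lemma~\ref{lemma:gap}, only dependent sets contribute to this sum. Applying the above linear map completes the proof.
\end{proof}

\section{Bounds for Definable Relations}\label{sec:bounds}

In this section, we turn Theorem~\ref{thm:decomp} into a dimension bound and derive Theorem~\ref{thm:main}. Throughout, $\rho=\rho_k(C)$.

\subsection{Products of Cocycles}

For a system $H$, let $\mathcal{M}_k(H)\subseteq\R^H$ be the span of all products of at most $k$ functions, each of which is a coordinate $f_i$ of some cocycle. The empty product is the constant $1$.

\begin{theorem}\label{thm:rank}
Every system $H$ with at most $n$ points satisfies $\dim\mathcal{M}_k(H)\leq n^{\rho+o(1)}$.
\end{theorem}

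\begin{proof}
Otherwise, for some $\gamma>0$ and arbitrarily large $n$, there is such a system with $\dim\mathcal{M}_k\geq n^{\rho+\gamma}$. Choose a set $H_0$ of $\dim\mathcal{M}_k$ elements such that $\mathcal{M}_k$ restricts onto $\R^{H_0}$, and give it the induced partitions. By Lemma~\ref{lemma:regular}, there is a regular sequence of subsystems $H$ of these systems $H_0$ with
\begin{equation}\label{eq:large}
T\geq n(H)^{\rho}\cdot T^{\Omega(1)} .
\end{equation}
Since cocycles restrict to cocycles, $\mathcal{M}_k(H)=\R^H$.

Apply Theorem~\ref{thm:decomp}. Then $\R^{H^*}$ is spanned by the constant function and by a bounded number of product spaces $F_{J_1,i_1}\cdots F_{J_h,i_h}$, where $1\leq h\leq k$ and the sets $J_1,\ldots,J_h$ are dependent. Fix one such space. Associate with each element $\tau$ the tuple $(v_1,\ldots,v_h)$, where $v_j$ is the $J_j$-link of $\tau$. On the elements with a given tuple, the product space has dimension at most $T^{o(1)}$.

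It remains to count the tuples. For a color $i$, let $K_i=\{j\mid i\in J_j\}$. The links $v_j$ with $j\in K_i$ are determined by the point of color $i$ that contains $\tau$. So the projection of the tuples to $K_i$ takes at most $n(H)$ values. Each $J_j$ contains the support of a nonzero codeword, so $J_1,\ldots,J_h$ have fractional transversal number at most $\rho$. By Lemma~\ref{lemma:shearer}, there are at most $n(H)^\rho$ tuples.

We conclude that $T/2\leq|H^*|\leq n(H)^{\rho}\cdot T^{o(1)}$, contradicting~\eqref{eq:large}.
\end{proof}

\subsection{The Kernel}

\begin{proof}[Proof of Item~1 of Theorem~\ref{thm:main}]
Let $\iota_1,\ldots,\iota_r$, $e$, and $p$ be as in Definition~\ref{def:definable}. Consider an instance with a set $V$ of $n$ variables and a nonempty set $\calF\subseteq V^r$ of constraints. The algorithm proceeds as follows.
\begin{enumerate}
\item Let $W$ be the space of all $x\in\Q^{V\times[r]}$ such that $(x(u_1,1),\ldots,x(u_r,r))\in C$ for every $(u_1,\ldots,u_r)\in\calF$. Compute a basis of $W$, and a set $\calF_1\subseteq\calF$ of at most $rn$ constraints that already defines $W$.
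\item For $\tau=(u_1,\ldots,u_r)\in\calF$, let $p_\tau$ be the polynomial on $W^e$ that maps $(x_1,\ldots,x_e)$ to the value of $p$ at the matrix $(x_j(u_i,i))_{j\in[e],\,i\in[r]}$. Compute a set $\calF_2\subseteq\calF$ whose polynomials form a basis of the span of all the $p_\tau$.
\item Return $\calF_1\cup\calF_2$.
\end{enumerate}
The polynomials have degree at most $k$ in at most $ern$ unknowns, so Gaussian elimination over $\Q$ performs both steps in polynomial time.

Suppose that an assignment $a:V\to D$ satisfies $\calF_1\cup\calF_2$. Let $x_j(u,i)$ be the $j$th entry of $\iota_i(a(u))$. The constraints of $\calF_1$ ensure that $x_1,\ldots,x_e\in W$. The constraints of $\calF_2$ ensure that the basis polynomials vanish at $(x_1,\ldots,x_e)$, and hence so do all the $p_\tau$. By Definition~\ref{def:definable}, the assignment satisfies $\calF$. The converse is immediate.

To bound the output, view $\calF$ as a system in which two constraints lie in the same point of color $i$ if they have the same $i$th variable. This system has at most $rn$ points, and every vector of $W$ defines a cocycle. The size of $\calF_2$ is the dimension of the span of the functions $\tau\mapsto p_\tau(x)$ with $x\in W^e$. These functions lie in $\mathcal{M}_k(\calF)$, so Theorem~\ref{thm:rank} gives $|\calF_2|\leq n^{\rho+o(1)}$. Since $\rho\geq 1$, the same bound holds for $|\calF_1\cup\calF_2|$.

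Finally, the algorithm cannot delete any constraint of a non-redundant instance. This gives the bound on $\NRD(R,n)$.
\end{proof}

\subsection{Tightness of the Exponent}

\begin{proof}[Proof of Item~2 of Theorem~\ref{thm:main}]
Choose nonzero codewords $z_1,\ldots,z_k$ whose supports have fractional transversal number $\rho$, and let $K_i=\{j\mid z_j(i)\neq 0\}$. By linear programming duality, there are $t_1,\ldots,t_k\geq 0$ with sum $\rho$ such that $\sum_{j\in K_i}t_j\leq 1$ for all $i$. For each $j$, pick $i_j$ with $z_j(i_j)\neq 0$. Let $R$ be the relation over $D=\{0,1\}^k$ defined by
\[
\iota_i(b)=(b_jz_j(i))_{j\in[k]}\qquad\text{and}\qquad p(M)=\prod_{j\in[k]}M_{j,i_j}.
\]

For an integer $N$, let $\Omega=\prod_j[\lfloor N^{t_j}\rfloor]$. For every $\omega\in\Omega$, introduce a constraint whose $i$th variable is the pair $(i,\omega|_{K_i})$. This gives at least $N^\rho/2^k$ distinct constraints on at most $rN$ variables.

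Fix $\omega^*\in\Omega$. Assign to the variable $(i,\omega|_{K_i})$ the vector $b$ in which $b_j=1$ exactly when $j\in K_i$ and $\omega_j=\omega_j^*$. In the matrix of the constraint $\omega$, row $j$ is then $z_j$ if $\omega_j=\omega^*_j$, and zero otherwise. All the rows lie in $C$, and $p$ is nonzero only for $\omega=\omega^*$. Hence the instance is non-redundant.
\end{proof}

\section{Applications}\label{sec:app}

We apply Theorem~\ref{thm:main} to $\BB$, and then to arbitrary relations that imply one linear equation.

\subsection{Permutation Matrices}

\begin{proof}[Proof of Theorem~\ref{thm:bool}]
Let $C\subseteq\Q^{3\times 3}$ consist of the matrices whose row and column sums vanish. Take $e=1$, and encode a bit $b$ in every position by $3b-1$. A Boolean matrix $X$ is encoded by a codeword exactly when it is a permutation matrix. The identity is the only permutation matrix with $X_{11}X_{22}\neq 0$. Therefore, the polynomial $p(M)=(M_{11}+1)(M_{22}+1)$ shows that $\BB$ is $(C,2)$-definable.

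View the support of a nonzero codeword as a set of edges of $K_{3,3}$. No vertex is incident with exactly one of these edges, so they contain a cycle. Since $K_{3,3}$ is cubic, two edge-disjoint cycles would be vertex-disjoint, and would need at least eight vertices. So every two supports intersect, and $\rho_2(C)=1$. Theorem~\ref{thm:main} gives the algorithm and the upper bound on the non-redundancy. Constraints on disjoint sets of variables give $\NRD(\BB,n)\geq\lfloor n/9\rfloor$.

By Schaefer's theorem~\cite{Sch78}, a Boolean relation defines an $\mathsf{NP}$-hard problem unless it contains a constant tuple or is closed under conjunction, disjunction, majority, or ternary parity. The relation $\BB$ contains no constant tuple. The three transposition matrices have disjoint supports, so applying any of the four operations to them gives the all-zero or the all-one matrix. Hence $\CSP(\BB)$ is $\mathsf{NP}$-hard.
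\end{proof}

The encoding may differ between positions. The same kernel therefore applies after negating any coordinates, which covers the form of the relation given in~\cite{CJP20}.

\subsection{Relations that Imply an Equation}

\begin{corollary}
Let $D\subseteq\Q$ be finite, let $r\geq 2$, and let $R\subseteq D^r$. Suppose that all the tuples of $R$ satisfy an equation $\sum_i\alpha_ia_i=\beta$ with rational coefficients, where $\alpha_i\neq 0$ for all $i$. Then $\CSP(R)$ has a kernel with $n^{r/2+o(1)}$ constraints, and $\NRD(R,n)\leq n^{r/2+o(1)}$.
\end{corollary}

\begin{proof}
Let $C$ consist of the vectors with sum zero, and let $\iota_i(a)=\alpha_ia-\beta/r$. These maps are injective. By interpolation on a finite grid, $R$ is $(C,k)$-definable for some $k$. Every nonzero codeword has at least two nonzero entries, so the weights $y_i=1/2$ show that $\rho_k(C)\leq r/2$. Theorem~\ref{thm:main} completes the proof.
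\end{proof}

\section{Concluding Remarks}\label{sec:conclude}

We have determined the exponent that the polynomial method achieves over the rationals once the linear equations of all constraints are imposed together. For $\BB$ this exponent is $1$, although the relation is unbalanced.

Our result concerns exponents only. The proof of Lemma~\ref{lemma:garland} gives no explicit rate for the $o(1)$ term, and Theorem~\ref{thm:bool} makes no claim about a bound of $O(n)$. The proof also relies on positivity over the reals, so it does not apply to codes over finite fields. A version of Theorem~\ref{thm:rank} in positive characteristic would extend the kernel to relations defined by modular equations, and appears to need different tools.

\end{document}
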